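# D₄ is optimal among four-dimensional sphere packings with a short period

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every packing of ℝ⁴ by parallel strings of touching unit balls has density at most π²/16, the density of the D₄ lattice. More generally, the bound holds for every packing invariant under a single nonzero translation of length at most 12/5, and D₄ is the only periodic optimum. We then remove the exact symmetry: it suffices that each ball have an approximate short period in a bounded neighbourhood. In that setting we also prove a linear stability estimate. The proofs need no computer.

## 1. Introduction

A *packing* is a set P of points at mutual distances at least 2, regarded as centres of unit balls. Write B(R) for the closed ball of radius R about the origin. The upper density of a packing in ℝ⁴ is

$$\delta(P)=\frac{\pi^2}{2}\limsup_{R\to\infty}\frac{|P\cap B(R)|}{\operatorname{vol}B(R)}.$$

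It is conjectured that δ(P) ≤ π²/16 = 0.61685…. This value is attained by the D₄ lattice, which we write as

$$\Lambda=2\mathbb Z^4\cup\big(2\mathbb Z^4+(1,1,1,1)\big).$$

Let Φ be the set of its 24 vectors of length 2. Its Voronoi cell is a regular 24-cell of volume 8, inradius 1 and circumradius √2.

### Previous results

Korkine and Zolotareff [10] proved the conjecture for lattices. The best general bound I know to be established is 0.63611, due to Cohn, de Laat and Salmon [6]. Li [11] showed that the Cohn–Elkies linear programming bound is not sharp in dimension 4.

In dimension 3, before Hales's proof of the Kepler conjecture (see [8]), Bezdek, Kuperberg and Makai [2] proved the sharp bound for packings of parallel strings of touching balls. This answered a question of Böröczky.

In dimension 4, Böröczky, Heppes and Makai [4] obtained the sharp bound for packings of translates of a two-dimensional layer of covering radius at most √2. Their Theorem 2.3 covers square and triangular layers of touching balls. Both [2] and [4] reduce the problem to a planar one.

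Packings made of translates of a lower-dimensional lattice are also central to Conway and Sloane's conjectural classification of optimal packings [7]. Salmon [14] recently proved sharp linear programming bounds for several such classes. In his solved cases the layers have codimension one, or the bound derives from the solutions in dimensions 8 and 24. To my knowledge, the case of strings in ℝ⁴, which has codimension three, was open.

A recent preprint [3] announces the unrestricted conjecture. As described in its introduction, its proof moves the neighbours of a ball radially into contact and then treats their directions as a code of minimal angle 60°. That move does not preserve the packing condition: two centres at distance 2 from each other and 2.1 from the origin subtend less than 57°. I therefore treat the conjecture as open. Nothing below uses [3].

### New results

**Theorem 1.** *Let P ⊂ ℝ⁴ be a packing with P + v = P for some vector v with 2 ≤ |v| ≤ 12/5. Then*

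$$\delta(P)\le \pi^2/16 ,$$

*with strict inequality if |v| > 2. If equality holds and P has four independent periods, then P is congruent to Λ.*

The case |v| = 2 solves the four-dimensional string problem. It contains [4, Theorem 2.3], since square and triangular layers are unions of parallel strings.

The second theorem assumes no symmetry. An *ε-period of P at x ∈ P* is a vector v with 2 ≤ |v| ≤ 12/5 such that

$$\operatorname{dist}(y\pm v,P)\le\varepsilon\quad\text{for both signs and all }y\in P\text{ with }|y-x|<1/\varepsilon .$$

The vector may depend arbitrarily on x. Let P_ε be the set of centres at which there is no ε-period. We measure the deviation of P from D₄ at x by

$$\eta(x)=\min_{U\in O(4)}\ \max_{r\in\Phi}\ \operatorname{dist}(x+Ur,P)\in[0,2].$$

**Theorem 2.** *There are constants ε, γ, C > 0 such that every finite packing F ⊂ ℝ⁴ satisfies*

$$\operatorname{vol}\big(F+B(2)\big)\ \ge\ 8|F|+\gamma\sum_{x\in F}\eta(x)-C|F_\varepsilon|. \tag{1}$$

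*Consequently every packing P ⊂ ℝ⁴ satisfies*

$$\delta(P)\le \pi^2/16+C\,\delta(P_\varepsilon).$$

So the exact bound π²/16 persists when the strings are slightly irregular or slowly bend. A packing denser than D₄ must have a positive upper density of balls with no ε-period. The constants in Theorem 2 come from compactness and are not explicit. I do not prove the unrestricted conjecture.

### Method

We project along v to a set in ℝ³. Its minimum distance alone does not give the sharp bound. However, the heights of the strings lie on a circle, and this also restricts triples and quadruples of projected points (Section 2). For |v| = 2, the densest set obeying these restrictions is the body-centred cubic lattice, which is the projection of D₄ (Sections 3 and 4). Theorem 2 follows by combining a local form of this result with the rigidity of the 24-cell (Sections 5 and 6).

The dissection in Section 3 is of the kind introduced by Rogers [13] and Marchal [12]; see also [8]. The infinitesimal rigidity argument in Section 5 follows Cohn, Jiao, Kumar and Torquato [5]. Section 6 uses the mass transport principle, as in [1]. The related problem of packing a four-dimensional slab was studied by Horváth [9], whose paper I have not been able to consult.

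## 2. The projection

Take v = (0,0,0,2d) with 1 ≤ d ≤ 6/5. Each orbit of translation by v is a *string*, with a base point in ℝ³ and a height in ℝ/2dℤ. Suppose two strings have base points x_i, x_j and heights at circular distance du_{ij}. Then

$$0\le u_{ij}\le1,\qquad |x_i-x_j|^2\ge4-d^2u_{ij}^2 . \tag{2}$$

In particular, distinct strings have distinct base points. Any three heights lie on a circle of length 2d, so

$$u_{12}+u_{13}+u_{23}\le2. \tag{3}$$

Call X ⊂ ℝ³ an *(a,b,c)-set* if open balls of radii a, b, c contain at most 1, 2, 3 points of X respectively.

**Lemma 3.** *Put L = 4 − d² ∈ [2.56, 3]. The base points form an (a,b,c)-set with*

$$a^2=\frac L4,\qquad b^2=\frac{L^2}{4(L-1)},\qquad c^2=\frac{L+2}{4}. \tag{4}$$

*Proof.* The claim for a follows from (2). For weights p_i ≥ 0 of sum 1 and any point q,

$$\max_i|x_i-q|^2\ \ge\ \sum_ip_i|x_i-q|^2\ \ge\ \sum_{i<j}p_ip_j|x_i-x_j|^2. \tag{5}$$

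For four points, summing (3) over the four triples gives Σu_{ij}² ≤ Σu_{ij} ≤ 4. With equal weights, the right side of (5) is at least (24 − 4d²)/16 = c².

For three points, label them so that u₁₂ ≥ u₁₃ ≥ u₂₃. The triple (u₁₂,u₁₃,u₂₃) then lies in the polytope with vertices

$$(0,0,0),\quad(1,0,0),\quad(1,1,0),\quad(1,\tfrac12,\tfrac12),\quad(\tfrac23,\tfrac23,\tfrac23).$$

Checking the vertices and using convexity gives u₁₂² + u₁₃² + (5/2)u₂₃² ≤ 2. Choose

$$p_1=\frac{L-2}{2(L-1)},\qquad p_2=p_3=\frac{L}{4(L-1)}.$$

Since L ≥ 5/2, we have p₂/p₁ ≤ 5/2. The right side of (5) is therefore at least

$$8p_1p_2+4p_2^2-2d^2p_1p_2=2Lp_1p_2+4p_2^2=b^2. \qquad\blacksquare$$

Since 5/2 ≤ L ≤ 3, the radii (4) satisfy

$$\frac{2a}{\sqrt3}\le b<c\le\frac{3a}{\sqrt5}. \tag{6}$$

## 3. A density theorem in three dimensions

In this section a, b, c are any positive numbers satisfying (6). In particular c² < 2a². For b ≤ ρ < c define

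$$J_\rho(\psi)=\int_0^\psi\frac{d\varphi}{c+\rho\cos\varphi},\qquad G(\rho,\psi)=2J_\rho(\psi)+J_\rho\!\left(\tfrac\pi2-2\psi\right),$$

and

$$Q(\rho)=\frac{a^2\sin2\psi}{3\,G(\rho,\psi)}\quad\text{with }\psi=\arccos\frac a\rho .$$

Put

$$\lambda_*=\min\left\{\frac{ac(a+c)}6,\ Q(b)\right\}.$$

**Theorem 4.** *Every finite (a,b,c)-set X satisfies* vol(X + B(c)) ≥ 4πλ∗|X|.

We develop the proof for a possibly infinite X, since we will need its local form. Fix 0 < λ ≤ λ∗. Let V_x be the Voronoi cell of x intersected with x + B(c). We cut V_x into cones with apex x. The *excess* of a cone is its volume minus λ times its solid angle at x. The excesses at x sum to vol V_x − 4πλ.

### 3.1 The dissection

Call a triangle with vertices in X *small* if its circumradius ρ is less than c. Then ρ ≥ b. Its sides lie in [2a, 2c), so it is acute.

Let y ∈ X \ {x} have h = |x − y|/2 < c, and let m be the midpoint of xy. The bisector plane of x and y meets the open ball of radius c about x in a disc centred at m. The face of V_x belonging to y is obtained, up to boundary, by removing from this disc all points closer to some third point z ∈ X than to x.

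The point m is strictly closer to x than to z. Otherwise

$$8a^2\le|x-z|^2+|y-z|^2\le|x-y|^2<4c^2,$$

which is false. Hence z removes something exactly when the disc contains a point equidistant from x, y and z, that is, when xyz is small. In that case z removes a circular segment. Its chord has distance s = √(ρ² − h²) from m and half-length ζ = √(c² − ρ²).

Segments removed by different points z are disjoint, because a common point would be at distance less than c from four points of X. The face therefore splits into circular sectors centred at m and isosceles triangles with apex m, one for each chord.

This divides V_x into three kinds of cones.

1. The cone over the spherical part of the boundary. Its ratio of volume to solid angle is c³/3.
2. Cones over sectors. For a sector of angle α, the volume is αh(c² − h²)/6 and the solid angle is α(1 − h/c). The ratio is hc(h + c)/6.
3. Cones over the isosceles triangles.

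Call the first two kinds *round*. Their ratios are at least ac(a + c)/6, so their excesses are nonnegative.

Cones of the third kind may have negative excess, and we group them. Each small triangle T has six of them, one for each endpoint of each side. Together they form the bipyramid over T whose apexes are the two points at distance c from all three vertices. Let E(T) be the sum of their excesses.

### 3.2 The bipyramid inequality

We use the standard formula for the solid angle ω spanned by vectors p, q, r:

$$\tan\frac\omega2=\frac{|\det(p,q,r)|}{|p||q||r|+\langle p,q\rangle|r|+\langle q,r\rangle|p|+\langle r,p\rangle|q|}. \tag{7}$$

**Lemma 5.** *Every small triangle T has E(T) ≥ 0. Equality requires that λ = Q(b), that T have circumradius b, and that two of its sides have length 2a.*

*Proof.* For a side of T write h = ρ cos ψ and s = ρ sin ψ. Each of the two cones belonging to this side has volume hsζ/3 = ζρ² sin(2ψ)/6. It consists of two congruent halves, each spanned by vectors of the form (h,0,0), (h,s,0), (h,s,ζ). By (7), its solid angle is

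$$4\arctan\frac{s\zeta}{(\rho+h)(c+\rho)}=4\arctan\left(\sqrt{\frac{c-\rho}{c+\rho}}\,\tan\frac\psi2\right)=2\zeta J_\rho(\psi).$$

Thus

$$E(T)=\zeta\sum_{i=1}^3\left(\frac{\rho^2}{3}\sin2\psi_i-4\lambda J_\rho(\psi_i)\right). \tag{8}$$

Since T is acute, ψ_i is the complement of the angle opposite the i-th side. Hence

$$\psi_1+\psi_2+\psi_3=\frac\pi2,\qquad \psi_i\le\psi_0:=\arccos\frac a\rho<\frac\pi4 .$$

For fixed ρ, these conditions define the convex hull of the permutations of (ψ₀, ψ₀, π/2 − 2ψ₀). Each summand in (8) is strictly concave on [0, π/2], because J_ρ is convex there. The minimum is therefore attained exactly at these vertices, which correspond to triangles with two sides 2a.

Since ρ²(2 sin 2ψ₀ + sin 4ψ₀) = 4a² sin 2ψ₀, we obtain

$$E(T)\ge4\zeta\,G(\rho,\psi_0)\,\big(Q(\rho)-\lambda\big).$$

The computation also shows that Q(ρ) is the ratio of volume to total solid angle for the six cones of this isosceles triangle.

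It remains to show that Q is strictly increasing. Parametrize by ρ = a/cos ψ. By (6), cos ψ ≥ √5/3 > 5/7, and so cos 2ψ ≥ 1/9. Therefore

$$\frac{d}{d\psi}\log\sin2\psi=2\cot2\psi\ge\frac29 .$$

On the other hand, ∂G/∂ρ < 0 and G ≥ π/(2(c + ρ)). Using ρ ≤ c, we also have

$$\frac{\partial G}{\partial\psi}=\frac2{c+\rho\cos\psi}-\frac2{c+\rho\sin2\psi}\le\frac2{c+\rho\cos\psi}-\frac2{c+\rho}\le\frac2{c+\rho}\cdot\frac{1-\cos\psi}{1+\cos\psi}.$$

Consequently

$$\frac{d}{d\psi}\log G\!\left(\frac a{\cos\psi},\psi\right)\le\frac4\pi\cdot\frac{1-\cos\psi}{1+\cos\psi}<\frac43\cdot\frac16=\frac29 .$$

So Q is strictly increasing, and Q(ρ) ≥ Q(b) ≥ λ. ∎

### 3.3 The local identity

Let n(x) ≥ 0 be the total excess of the round cones at x. For a small triangle T containing x, let e(T,x) be the total excess of its two cones with apex x. Define

$$g(x)=n(x)+\frac13\sum_{T\ni x}E(T),\qquad \tau(x,y)=\frac13\sum_{T\ni x,y}\big(e(T,x)-e(T,y)\big).$$

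Then

$$\operatorname{vol}V_x=4\pi\lambda+g(x)+\sum_{y\in X}\tau(x,y),\qquad g\ge0,\qquad\tau(x,y)=-\tau(y,x). \tag{9}$$

For finite X, the sets V_x tile X + B(c). Summing (9) with λ = λ∗ proves Theorem 4. ∎

## 4. Proof of Theorem 1

From now on a, b, c are given by (4).

**Lemma 6.** *For 1 ≤ d ≤ 6/5,*

$$\frac{ac(a+c)}6>\frac1{\pi d}\qquad\text{and}\qquad Q(b)\ge\frac1{\pi d}.$$

*The second inequality is an equality exactly when d = 1.*

*Proof.* The functions d, a, c and a + c of d are positive and concave. Their product is log-concave, so its minimum is at an endpoint. The endpoint values are

$$\frac{3\sqrt5+5\sqrt3}{8}=1.921\ldots,\qquad 0.96\,\big(0.8\sqrt{1.14}+1.14\big)=1.914\ldots$$

Both exceed 6/π = 1.909…. This proves the first inequality.

For the second, put H = √(2 − d²) and consider the tetrahedron with vertices (±1,0,0) and (0,±1,H). Each face has sides 2a, 2a, 2 and circumradius b. The circumcentre (0,0,H/2) is at distance c from the vertices.

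The four pyramids from the circumcentre over the faces are thus halves of the extremal bipyramid of Lemma 5. Hence Q(b) is the volume 2H/3 of the tetrahedron divided by the sum of its four equal solid angles. Formula (7) gives

$$Q(b)=\frac{H}{12\arctan\dfrac{H}{L-1+\sqrt L}}.$$

Put N = d(3 − d² + √(4 − d²)) and k = dH, so that k² = 1 − (d² − 1)². Then

$$\frac1{12\,d\,Q(b)}=\frac{\arctan(k/N)}{k}=\int_0^1\frac{ds}{N+k^2s^2/N}. \tag{10}$$

At d = 1 we have k = 1 and N = N₀ := 2 + √3, and (10) equals π/12.

The function N is concave on [1, 6/5], and N(6/5) = 3.792. Hence N − N₀ ≥ 0.29(d − 1). Also (d² − 1)² ≤ 0.968(d − 1), N > 3.73 and NN₀ > 13. For d > 1 and 0 ≤ s ≤ 1, it follows that

$$\begin{aligned}\left(N+\frac{k^2s^2}{N}\right)-\left(N_0+\frac{s^2}{N_0}\right)&=(N-N_0)\left(1-\frac{s^2}{NN_0}\right)-\frac{s^2(d^2-1)^2}{N}\\&\ge\left(\frac{12}{13}\cdot0.29-\frac{0.968}{3.73}\right)(d-1)>0 .\end{aligned}$$

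So (10) is less than π/12 when d > 1. ∎

We may therefore take λ = 1/(πd) in (9). We do so for the rest of the paper.

**Lemma 7.** *If P is nonempty and g vanishes on the whole set X of base points, then d = 1 and P is congruent to Λ.*

*Proof.* If d > 1, every round cone of positive volume and every small triangle has positive excess, so g > 0. Hence d = 1, and

$$a^2=\tfrac34,\qquad b^2=\tfrac98,\qquad c^2=\tfrac54.$$

By Lemmas 5 and 6, there are no round cones of positive volume, and every small triangle has sides √3, √3, 2. In particular each V_x is the entire Voronoi cell. Each Voronoi facet is a union of the isosceles triangles of Section 3.1, with ζ² = 1/8.

Consider the facet between x and y. There are two cases.

- If |x − y| = 2, then s² = 1/8. Exactly four small triangles surround xy, at angular steps of 90°. Their third vertices lie in the bisector plane, at distance √2 from the midpoint.
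- If |x − y| = √3, then s² = 3/8. Exactly six small triangles surround xy, at steps of 60°. Their third vertices are at distance √(8/3) from the line xy, and each is at distance 2 from exactly one of x and y. These two types alternate, since consecutive vertices of the same type would be only √(8/3) < √3 apart.

In both cases, one small triangle on xy determines all the others. The body-centred cubic lattice Γ = 2ℤ³ ∪ (2ℤ³ + (1,1,1)) has exactly these patterns around its pairs at distances 2 and √3.

Place a copy of Γ so that it contains one small triangle of X. Whenever it contains a small triangle, it contains all those sharing a side with it. Small triangles correspond to Voronoi edges, and their sides correspond to Voronoi facets. The facets of a cell are connected through edges, and the cells are connected through facets. Hence X ⊂ Γ. Every point of space is within c < √3 of X, so X = Γ.

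Finally, (2) forces the heights of strings whose base points are √3 apart to differ by 1 modulo 2. Such pairs connect Γ, so P is congruent to Λ. ∎

*Proof of Theorem 1.* By Lemma 3 and Theorem 4, any axis-parallel cube of side R contains at most

$$\frac{(R+2c)^3}{4\pi\lambda_*}\left(\frac R{2d}+1\right)$$

centres. The upper number of centres per unit volume is therefore at most 1/(8πdλ∗). By Lemma 6 this is at most 1/8, strictly so if d > 1.

If P has four independent periods, its group of periods is a lattice containing v, so X is periodic. If also δ(P) = π²/16, the Voronoi cells of X have mean volume 4/d = 4πλ. Averaging (9) over a period cancels the terms τ and gives g ≡ 0. Lemma 7 completes the proof. ∎

The argument also gives an explicit bound for finite strings.

**Corollary 8.** *A packing of ℝ⁴ by translates of a string of k touching collinear unit balls has density at most*

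$$\frac{\pi^2}{16}\cdot\frac{2k}{2k-1}.$$

*Proof.* Consider the strings whose lowest centres have heights in a given interval of length 2k − 1. For any two of them, the least height difference between their centres equals the circular distance of their heights modulo 2. So (2) and (3) hold with d = 1, and the base points have density at most 1/4. There are therefore at most k/(4(2k − 1)) centres per unit volume. ∎

This is below the general bound of [6] for k ≥ 17.

## 5. Packings close to D₄

For any packing P ⊂ ℝ⁴, let W_x be the Voronoi cell of x intersected with x + B(2). Put w(x) = vol W_x.

**Lemma 9.**

*(a) There are η₀, κ > 0 such that η(x) < η₀ implies w(x) ≥ 8 + κη(x).*

*(b) For each R there are K and C′ with the following property. Suppose η(y) ≤ α ≤ 1/C′ for all centres y with |y − x| < K. Then there is U ∈ O(4) such that, within distance R of x, each point of P is within C′α of x + UΛ, and conversely.*

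*Proof of (a).* Take x = 0, write η = η(0), and suppose the identity attains the minimum defining η. There are centres r + ξ_r, for r ∈ Φ, with |ξ_r| ≤ η.

Every direction is within 45° of a vector of Φ, because the 24-cell has circumradius √2. Any further centre q ≠ 0 therefore satisfies |q|² − 2√2|q| + 4 ≥ (2 − η)². Since |q| ≥ 2, this gives

$$|q|\ge2\sqrt2-2\eta. \tag{11}$$

Such centres affect the Voronoi cell only within O(η) of the vertices of the 24-cell.

The facet of the 24-cell belonging to r is an octahedron of volume 4/3 centred at r/2. To first order, its outward displacement is an affine function with value ⟨ξ_r, r⟩/4 at the centre. Hence

$$w(0)=8+\frac S3+O(\eta^2),\qquad S=\sum_{r\in\Phi}\langle\xi_r,r\rangle. \tag{12}$$

Call r, r′ ∈ Φ *adjacent* if |r − r′| = 2. The packing condition gives

$$\langle\xi_r,r\rangle\ge-\eta^2/2,\qquad \langle\xi_r-\xi_{r'},r-r'\rangle\ge-2\eta^2\quad(r,r'\text{ adjacent}).$$

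The first family of quantities sums to S. The second, over unordered pairs, sums to 4S, because the eight vectors adjacent to r sum to 4r. So each of these quantities is O(σ), where σ = |S| + η².

Put β(r,r′) = ⟨ξ_r, r′⟩ + ⟨r, ξ_{r′}⟩. We have shown that β = O(σ) on equal and adjacent pairs. Every linear relation Σm_i r_i = 0 gives Σ_{i,j} m_i m_j β(r_i,r_j) = 0. We apply this to the remaining pairs.

- The relation r + (−r) = 0 gives β(r,−r) = O(σ).
- If r and r′ make an angle of 120°, then r + r′ lies in Φ and is adjacent to both. This gives β(r,r′) = O(σ).
- If r ⊥ r′, then r + r′ is the sum of exactly three orthogonal pairs in Φ, and vectors from different pairs are adjacent. Any two of the three corresponding values of β therefore sum to O(σ). So each is O(σ).

Thus β = O(σ) on all pairs. Let A be the skew-symmetric part of the linear map that sends each coordinate vector 2e_i ∈ Φ to ξ_{2e_i}. The bounds on β(2e_i, 2e_j) and β(r, 2e_i) give ξ_r = Ar + O(σ) for all r. Also A = O(η).

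Using U = exp A in the definition of η, we get η = O(|S| + η²). Since S ≥ −12η², this forces S ≥ κ′η for small η and an absolute κ′ > 0. Now (12) proves (a).

*Proof of (b).* Normalize as above, and let y be the centre near some r₀ ∈ Φ. Let U′ attain the minimum defining η(y).

The centre 0 and the eight centres near the vectors adjacent to r₀ are all at distance 2 + O(α) from y. By (11) applied at y, they are among the 24 centres near y + U′Φ. Let r₁, …, r₉ ∈ Φ be −r₀ and the eight vectors r′ − r₀ with r′ adjacent to r₀. We obtain s₁, …, s₉ ∈ Φ with U′s_j = r_j + O(α).

Inner products in Φ are integers, so for small α the two lists have the same Gram matrix. The r_j generate Λ. Hence the orthogonal map M with Mr_j = s_j preserves Λ, and U′M = I + O(α). It follows that there is a centre within O(α) of each point of r₀ + Φ.

Repeating this a bounded number of times gives a centre within O(α) of every point of Λ ∩ B(R + 2). There are no other centres in B(R), because Λ has covering radius √2 < 2. ∎

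In particular, a nonempty packing with η ≡ 0 is congruent to Λ.

We next lift (9) to four dimensions. For x ∈ P, write x̄ for its base point and x₄ for its last coordinate.

**Lemma 10.** *There are constants K and C₁ with the following property. For every packing P with a period v of length 2d ∈ [2, 12/5], there is an antisymmetric function t on P × P such that*

$$w(x)\ge8+2d\,g(\bar x)+\sum_{y\in P}t(x,y) \tag{13}$$

*and*

$$\sum_{y\in P}|t(x,y)|\le C_1\sum_{z\in P,\ |z-x|<K}\eta(z). \tag{14}$$

*It depends measurably on (P,v,x,y), and is unchanged when P, x and y are translated together.*

*Proof.* The prisms Π_x = V_{x̄} × [x₄ − d, x₄ + d] have disjoint interiors. Since c² + d² < 4, each Π_x lies in x + B(2) and so is covered by the sets W_y. Define t = t₁ + t₂, where

$$t_1(x,y)=\tau(\bar x,\bar y)\,\max\{0,\,2d-|x_4-y_4|\},$$

$$t_2(x,y)=\operatorname{vol}(W_x\cap\Pi_y)-\operatorname{vol}(W_y\cap\Pi_x).$$

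As y runs through one string, the weights in t₁ sum to 2d. Multiplying (9) by 2d therefore gives

$$\operatorname{vol}\Pi_x=8+2d\,g(\bar x)+\sum_yt_1(x,y).$$

Also Σ_y t₂(x,y) ≤ w(x) − vol Π_x. This proves (13).

The function t is uniformly bounded and vanishes for |x − y| > 4. Its value at (x,y) depends only on v and the centres within distance 10 of x. By Lemma 9(b), it suffices for (14) to show that t(x,y) = O(α) when α is small and P is α-close to a copy of Λ within distance 20 of x.

For an exact copy of Λ we have t = 0. Indeed, reflection in the midpoint of xy preserves the packing and the whole construction, and it exchanges x and y. So t(x,y) = t(y,x) = −t(x,y).

In the perturbed case, v is within O(α) of a vector of the lattice. That vector has length 2, since the next length is 2√2 > 12/5. Thus d = 1 + O(α). After rotating the lattice by O(α), we may assume that this vector is parallel to v.

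The boundedly many half-spaces, balls and cylinders defining the relevant sets W and Π have moved by O(α). So t₂ has changed by O(α).

Near x̄, the set X is O(α)-close to a copy of Γ. The only nonzero distances in Γ that are at most √5 are √3 and 2. Every triangle of Γ with such sides has sides √3, √3, 2, and its circumradius √(9/8) is strictly less than √(5/4). The list of small triangles is therefore unchanged by the perturbation. Each e(T,·) is a smooth function of d and the side lengths near these values, so t₁ has also changed by O(α). ∎

## 6. Proof of Theorem 2

A packing that violates (1) might look like D₄ at almost all of its centres. We therefore take a limit normalized by the total deviation Ση rather than by the number of centres.

Suppose (1) fails for all choices of constants. Then there are finite packings F_n with

$$\sum_{x\in F_n}\big(w(x)-8\big)<\frac{\theta_n}{n}-n\,\big|(F_n)_{1/n}\big|,\qquad\theta_n:=\sum_{x\in F_n}\eta(x)>0. \tag{15}$$

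Here we used that the sets W_x tile F_n + B(2).

**Step 1: the limit measure.** The packings containing 0 form a compact metrizable space under local convergence. Remove the compact set {UΛ : U ∈ O(4)}, and call the remaining locally compact space 𝒴. We regard w and η, evaluated at 0, as continuous functions on 𝒴. Define

$$\nu_n=\frac1{\theta_n}\sum_{x\in F_n}[F_n-x],$$

where [P] is the unit point mass at P. Then ∫η dν_n = 1.

Put M_K(P) = Σ_{y∈P, |y|<K} η(y). An open ball of radius K contains at most (K + 1)⁴ centres, so ∫M_K dν_n ≤ (K + 1)⁴. By Lemma 9(b), the increasing open sets {M_K > 1/K} cover 𝒴. The measures ν_n are therefore uniformly bounded on each compact set.

Pass to a subsequence converging vaguely to a Radon measure ν on 𝒴. It may have infinite mass, but ∫η dν ≤ 1.

**Step 2: mass transport.** On the space of pairs (P,y) with P ∈ 𝒴 and y ∈ P, the map (P,y) ↦ (P − y, −y) is an involutive homeomorphism. Each ν_n satisfies

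$$\int\sum_{y\in P}f(P,y)\,d\nu_n=\int\sum_{y\in P}f(P-y,-y)\,d\nu_n, \tag{16}$$

since both sides are the same finite double sum.

If f is continuous with compact support, then so are both inner sums. Hence (16) passes to ν for such f. It is then an equality of Radon measures, so it holds for ν for every Borel f that is nonnegative or integrable. In particular,

$$\int M_K\,d\nu\le(K+1)^4\int\eta\,d\nu<\infty. \tag{17}$$

**Step 3: properties of ν.** The set Z = {η ≥ η₀} is compact in 𝒴, and ν_n(Z) ≤ 1/η₀. With C₀ = 8 + 2κ, Lemma 9(a) gives

$$w-8\ge\kappa\eta-C_0\mathbf 1_Z .$$

Let O_ε be the set of packings in 𝒴 with no ε-period at 0. It is open, and it grows as ε decreases. From (15),

$$\kappa-\frac1n+n\,\nu_n(O_{1/n})\le C_0\,\nu_n(Z)\le\frac{C_0}{\eta_0}.$$

This has two consequences. First, since Z is compact,

$$\nu(Z)\ge\limsup_n\nu_n(Z)\ge\kappa/C_0>0. \tag{18}$$

Second, since O_ε is open, ν(O_ε) = 0 for every ε > 0. A limit of ε-periods as ε → 0 is an exact period. So ν-almost every packing has a period of length in [2, 12/5].

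Now let χ be continuous with compact support, with 0 ≤ χ ≤ 1 and χ = 1 on Z. Since w ≥ 8 outside Z, (15) gives ∫χ(w − 8) dν_n < 1/n. Let n → ∞, and then let χ increase to 1. We obtain

$$\int(w-8)\,d\nu\le0. \tag{19}$$

The integral is well defined, because its negative part is bounded and supported on Z.

**Step 4: the contradiction.** A packing has only finitely many periods of length in [2, 12/5]. Choose the lexicographically least one. This choice is measurable and is unchanged when the packing is translated. Apply Lemma 10 with this period.

By (14) and (17), Σ_y |t(0,y)| is ν-integrable. Antisymmetry and (16) then give ∫Σ_y t(0,y) dν = 0.

Integrating (13) and using (19), we find that g vanishes at the string through 0, ν-almost everywhere. Apply (16) to the indicator of the event that g is positive at the string through y. This shows that, for ν-almost every P, the function g vanishes at every string.

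By Lemma 7, ν-almost every P is then of the form UΛ. These packings were removed from 𝒴, so ν = 0. This contradicts (18) and proves (1).

Finally, apply (1) to F = P ∩ B(R). A point of F_ε that is not in P_ε lies within a bounded distance of the boundary sphere, so there are O(R³) such points. Hence

$$8\,|P\cap B(R)|\le\operatorname{vol}B(R+2)+C\,|P_\varepsilon\cap B(R)|+O(R^3).$$

Letting R → ∞ gives the density bound. ∎

Keeping the term γΣη in this last step gives stability. If δ(P_ε) = 0 and the density of P exists and equals π²/16 − Δ, then

$$\limsup_{R\to\infty}\frac{1}{\operatorname{vol}B(R)}\sum_{x\in P\cap B(R)}\eta(x)\le\frac{16\,\Delta}{\pi^2\gamma}.$$

## 7. What remains open

Periodic packings approach the optimal density, so Theorem 1 with no restriction on |v| is equivalent to the full four-dimensional conjecture. The present argument stops slightly above 12/5, where the first inequality of Lemma 6 fails. The next length at which D₄ itself has a period is |v| = 2√2. There the radii b and c in (4) coincide, and a different dissection will be needed.
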